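\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bl}{\mathsf{b}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Mbar}{\overline{M}}

\begin{document}

\title[L-equivalence and the Kodaira dimension]{L-equivalence, quantum cohomology and the Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

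\begin{abstract}
Two smooth projective varieties are L-equivalent if their classes in the Grothendieck ring agree once the affine line is inverted. They need not be birational, and we ask how much of the birational classification they share.
We prove that a variety L-equivalent to a smooth minimal model is not uniruled, and that cup product with the powers of the canonical class has the same ranks on both. In particular, L-equivalent smooth minimal models have the same numerical Kodaira dimension, in every dimension.
We also show that arbitrary L-equivalent surfaces have the same Kodaira dimension, and that a variety whose class is a Laurent polynomial in the affine line is rationally connected. The proofs recover the cohomological grading from the formal quantum connection.
\end{abstract}

\maketitle

\section*{Highlights}
\begin{itemize}
\item Having numerically trivial canonical class is invariant under L-equivalence. Among smooth minimal models, so is being of general type.
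\item The Kodaira dimension of a surface is determined by its class in $K_0(\mathrm{Var}_\C)[\LL^{-1}]$, even when its Hodge structures are those of a rational surface.
\item If $[X]\in\Z[\LL^{\pm1}]$, then $X$ is rationally connected. This is the first case of a bound for the dimension of the maximal rationally connected quotient.
\end{itemize}

\section{Introduction}

The Grothendieck ring $K_0(\mathrm{Var}_\C)$ records complex varieties up to cutting and pasting. Let $\LL=[\mathbb{A}^1]$. Unless otherwise stated, varieties in this paper are smooth, connected and projective over $\C$. The class of such a variety carries a great deal of birational information.

\begin{prop}[Larsen--Lunts \cite{LaLu}]\label{prop:LL}
Two varieties have the same class in $K_0(\mathrm{Var}_\C)/(\LL)$ if and only if they are stably birational.
\end{prop}

\noindent
Consequently, varieties with the same class in $K_0(\mathrm{Var}_\C)$ are either both uniruled or birational to each other \cite{LiSe}, and so have the same Kodaira dimension.

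Motivic integration uses instead the localization
$$\cM=K_0(\mathrm{Var}_\C)[\LL^{-1}],$$
about which Proposition \ref{prop:LL} says nothing. Following Kuznetsov and Shinder \cite{KuSh}, we call $X$ and $Y$ \emph{L-equivalent} if $[X]=[Y]$ in $\cM$. Birational information is really lost here: there are L-equivalent Calabi--Yau threefolds \cite{Bor, Mar} and K3 surfaces \cite{KuSh} that are not birational. These examples are also derived equivalent. Derived equivalence preserves the Kodaira dimension, the nefness of the canonical class and its numerical dimension \cite{Kaw02, Orl}, and it is natural to ask whether L-equivalence does too.

The usual invariants of L-equivalence are the Hodge numbers, the class of the Chow motive \cite{GiSo}, and refinements built from integral cohomology, Picard schemes and integral Hodge structures \cite{Eke, Efi}. They take no account of the canonical class, and as far as we know the question has been open already for surfaces.

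We call $X$ \emph{minimal} if $K_X$ is nef. A point is minimal. The numerical Kodaira dimension of a minimal variety is
$$\nu(X)=\max\{j\mid c_1(X)^j\neq0 \mbox{ in } H^{2j}(X,\Q)\}.$$
It equals the Kodaira dimension $\kappa(X)$ if $\nu(X)\in\{0,\dim X\}$ or $\dim X\le 3$ \cite{Kaw92}, and in general this equality is the assertion of abundance. Our main result combines \textbf{Theorem \ref{thm:ranks}} and \textbf{Theorem \ref{thm:nef}}.

\begin{thm}\label{main:minimal}
Let $X$ be a minimal variety of dimension $n$, and let $Y$ be any variety that is L-equivalent to $X$.
\begin{enumerate}[label=\rm(\arabic*)]
\item For all $i,j\geq0$, the maps
$$c_1(X)^j: H^i(X,\Q)\to H^{i+2j}(X,\Q),\qquad c_1(Y)^j: H^i(Y,\Q)\to H^{i+2j}(Y,\Q)$$
have the same rank. In particular, $\nu(Y)=\nu(X)$ if $Y$ is minimal.
\item $Y$ is not uniruled.
\item If $n\leq3$ or $\nu(X)\leq1$, then $Y$ is minimal.
\end{enumerate}
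\end{thm}

\noindent
Thus $K_X\equiv0$ implies $K_Y\equiv0$ in every dimension, and $\kappa(Y)=\kappa(X)$ when $n\le3$. In low dimension we can also compare varieties of which neither is minimal.

\begin{thm}\label{main:low}
Let $X$ and $Y$ be L-equivalent varieties of dimension $n$.
\begin{enumerate}[label=\rm(\arabic*)]
\item If $n\le4$, and $X$, $Y$ are birational to minimal varieties $X_0$, $Y_0$, then $X_0$ and $Y_0$ have the same Betti numbers and $\nu(X_0)=\nu(Y_0)$.
\item If $n=2$, then $\kappa(X)=\kappa(Y)$. If this number is nonnegative, the minimal models of $X$ and $Y$ have the same $K^2$.
\end{enumerate}
\end{thm}

\begin{example}
A rational elliptic surface, a Dolgachev surface and the blow-up of a Barlow surface at one point are all simply connected, with $p_g=0$ and $b_2=10$. So their integral Hodge structures and their Picard groups are isomorphic. Their Kodaira dimensions are $-\infty$, $1$ and $2$. Hence their classes in $\cM$ are pairwise distinct.
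\end{example}

At the other end of the classification we have the following substitute for Proposition \ref{prop:LL}. Let $\cM_e\subset\cM$ be the $\Z[\LL^{\pm1}]$-submodule spanned by the classes of minimal varieties of dimension at most $e$.

\begin{thm}\label{main:mrc}
If $[X]\in\cM_e$, then the maximal rationally connected quotient of $X$ has dimension at most $e$. In particular:
\begin{enumerate}[label=\rm(\alph*)]
\item if $[X]\in\Z[\LL^{\pm1}]$, then $X$ is rationally connected;
\item a variety L-equivalent to a rational threefold is rationally connected;
\item a variety L-equivalent to a ruled surface, a ruled threefold or a rational fourfold is uniruled.
\end{enumerate}
\end{thm}

The proofs use the connection attached to big quantum cohomology, which splits formally into blocks according to the eigenvalues of the Euler field. By the decomposition theorems of Iritani \cite{Iri} and Iritani--Koto \cite{IrKo}, these blocks add up under blow-ups and projective bundles. The idea of turning them into invariants is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, who call them atoms, observe that a minimal variety has only one, and apply them to rationality problems. The homomorphism $\bl$ of Section \ref{sec:measure} is a formal version of their construction. We include a proof in the form that we need, without claiming it as new.

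Two further steps give our results. The first is a rigidity statement, Lemma \ref{lem:rigid}. It shows that if the quantum connection of $Y$ is formally isomorphic to that of a minimal variety with the same Betti numbers, then quantum multiplication by the Euler field of $Y$ raises degrees. Its proof compares the $V$-filtration at zero with a lattice at infinity, as in the theory of Birkhoff's problem \cite{Sab}. The second step, Proposition \ref{prop:fibre}, turns the class of a maximal rationally connected fibre into an endomorphism of the quantum connection that remembers its codimension. The same class is used in Galkin's observation that semisimple quantum cohomology forces rational connectedness; see Lin, Zhang and Zhang \cite[Proposition 2.2]{LZZ}. Case (a) of Theorem \ref{main:mrc} can also be deduced from that observation and the additivity of blocks.

We do not settle the invariance of the Kodaira dimension or of uniruledness for arbitrary varieties of dimension at least three. For uniruledness, the missing statement is the following. It is in the spirit of Kontsevich's proposal to bound the exponents of a block by the dimension, and its terms are defined in Section \ref{sec:criteria}.

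\begin{conjecture}\label{conj:width}
Let $Y$ be uniruled of dimension $n$. Over any field extension, every endomorphism of weight $n$ of the quantum connection of $Y$ vanishes modulo $z$.
\end{conjecture}

\begin{prop}\label{prop:cond}
If Conjecture \ref{conj:width} holds in dimension $n$, then uniruledness is invariant under L-equivalence in dimension $n$.
\end{prop}

\noindent
None of the theorems above depends on this conjecture.

Section \ref{sec:criteria} sets up the blocks and proves Theorem \ref{main:mrc}. Section \ref{sec:minimal} contains the proof of Theorem \ref{main:minimal}. Theorem \ref{main:low} and Proposition \ref{prop:cond} are proved in Section \ref{sec:low}.

\section{Criteria for L-equivalence}\label{sec:criteria}

\subsection{Formal connections}
Let $k$ be an algebraically closed field containing $\C$. All field embeddings below are $\C$-linear. A \emph{connection} over $k$ is a free $k[[z]]$-module $M$ of finite rank with a $k$-linear map $\nabla:M\to z^{-1}M$ such that
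$$\nabla(gs)=z\frac{dg}{dz}s+g\nabla s,\qquad g\in k[[z]],\ s\in M.$$
Its \emph{leading operator} is the endomorphism $U$ of $M/zM$ induced by $-z\nabla$. \emph{Twisting} by $c\in k$ replaces $\nabla$ by $\nabla-c/z$, and so replaces $U$ by $U+c$. A \emph{block} is a nonzero connection whose leading operator has only one eigenvalue.

For $m\in\Z$, a \emph{morphism of weight $m$} is a $k[[z]]$-linear map $f:M\to M'$ with
$$\nabla'\circ f=f\circ(\nabla+m).$$
Isomorphisms are always of weight zero. The next lemma is the classical formal splitting lemma.

\begin{lemma}\label{lem:split}
\begin{enumerate}[label=\rm(\arabic*)]
\item If the leading operators of $M$ and $M'$ have no common eigenvalue, then every morphism $M\to M'$ of any weight is zero.
\item Every connection is uniquely a direct sum of blocks with distinct eigenvalues. This decomposition commutes with twists and field extensions, and is preserved by endomorphisms of any weight.
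\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose bases, and suppose that $f=z^jf_j+O(z^{j+1})$. The coefficient of $z^{j-1}$ in the equation for $f$ gives $U'f_j=f_jU$, so $f_j=0$.

(2) Write $\nabla=z\partial_z+z^{-1}\sum_{i\geq0}A_iz^i$ in a basis adapted to the generalized eigenspaces of $A_0=-U$. For $j\ge1$, the change of basis $1+z^jT$ fixes $A_0,\dots,A_{j-1}$ and adds $[A_0,T]$ to $A_j$. We can choose $T$ so that $A_j$ becomes block diagonal. The product of these changes of basis converges $z$-adically, which proves existence. The other assertions follow from (1).
\end{proof}

\begin{defn}
Blocks over $k$ and $k'$ are \emph{equivalent} if they become isomorphic, up to a twist, after embedding $k$ and $k'$ in a common algebraically closed field.
\end{defn}

\noindent
This relation is transitive, because two extensions of a field embed over that field in a common extension.

Now let $H=\bigoplus_{a\in\frac12\Z}H_a$ be a nonzero finite-dimensional graded $k$-vector space, and let $\mu$ act on $H_a$ by the scalar $a$. For $U\in\operatorname{End}(H)$ put
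$$M(H,U)=H[[z]],\qquad \nabla=z\partial_z-z^{-1}U+\mu .$$
We call $U$ \emph{ascending} if $U(H_a)\subset H_{\geq a+1}$ for all $a$. In this case $U$ is nilpotent, so $M(H,U)$ is a block, and we write $U_1$ for the homogeneous component of $U$ of degree one.

For $a\in\frac12\Z$, let $V^a\subset H((z))$ consist of the series involving only the spaces $z^jH_b$ with $j+b\geq a$. These are finitely generated $k[[z]]$-modules, their union is $H((z))$, and $zV^a=V^{a+1}$. If $U$ is ascending, then $\nabla$ preserves each $V^a$ and acts on $V^a/V^{a+1/2}$ as $a-z^{-1}U_1$. Hence
\begin{equation}\label{eq:V}
\mbox{the only eigenvalue of $\nabla$ on $V^a/V^{a+1/2}$ is $a$.}
\end{equation}
The image of $V^a\cap H[[z]]$ modulo $z$ is $H_{\geq a}$.

\begin{lemma}\label{lem:filter}
Let $U\in\operatorname{End}(H)$ and $U'\in\operatorname{End}(H')$ be ascending.
\begin{enumerate}[label=\rm(\arabic*)]
\item If $f:M(H,U)\to M(H',U')$ has weight $m$, then its reduction $f_0$ modulo $z$ maps $H_{\geq a}$ to $H'_{\geq a+m}$ for all $a$.
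\item If $M(H,U)\cong M(H',U')$, then there is a graded isomorphism $H\cong H'$ carrying $U_1$ to $U'_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $V^a$ is finitely generated, $f(V^a)\subset V'^{\,b}$ for some $b$. The induced map $V^a/V^{a+1}\to V'^{\,b}/V'^{\,b+1/2}$ intertwines $\nabla+m$ and $\nabla'$. If $b<a+m$, it is zero by \eqref{eq:V}, and we may replace $b$ by $b+\frac12$. Thus $f(V^a)\subset V'^{\,a+m}$, and (1) follows.

For (2), apply (1) to an isomorphism $f$ and to its inverse. Then $f_0$ is an isomorphism of filtered spaces with $f_0U=U'f_0$. Its associated graded map has the required property.
\end{proof}

\subsection{Quantum cohomology}
We use the standard properties of genus-zero Gromov--Witten invariants, for which see \cite{CoKa}. Let $X$ be a variety of dimension $n$. Put $\deg\alpha=i/2$ for $\alpha\in H^i(X)=H^i(X,\C)$, and grade $H=H^*(X)$ by $H_a=H^{2a+n}(X)$. Let $N(X)$ be the monoid of effective curve classes in $H_2(X,\Z)/\mathrm{torsion}$. For $d\in N(X)$, the bracket $\langle\cdots\rangle_d$ denotes the sum of the genus-zero invariants over the classes lying above $d$.

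Choose a homogeneous basis $\{\phi_i\}$ of $\bigoplus_{p\geq2}H^{2p}(X)$, and put $t=\sum t_i\phi_i$. Give the variable $t_i$ degree $1-\deg\phi_i<0$, and give the symbol $x^d$ degree $c_1(X)\cdot d$. Let $\Lambda_X$ be the graded ring whose part of degree $m$ consists of all formal sums
$$\sum_{d\in N(X)}a_d(t)\,x^d,\qquad a_d\in\C[t]\mbox{ homogeneous of degree }m-c_1(X)\cdot d.$$
It is a domain, as one sees from the terms of least degree against an ample class. Let $k_X$ be an algebraic closure of its fraction field.

The big quantum product and the Euler field are given by
$$\int_X(\alpha\star\beta)\cup\gamma=\sum_{d,\,l}\frac{x^d}{l!}\langle\alpha,\beta,\gamma,\underbrace{t,\dots,t}_{l}\rangle_d,\qquad
E=c_1(X)+\sum_i(1-\deg\phi_i)t_i\phi_i .$$
The operator $U_X=E\star$ has entries in $\Lambda_X$. The \emph{quantum connection} of $X$ is
$$M_X=M\big(H^*(X)\otimes k_X,\,U_X\big).$$
Nothing is lost by omitting the parameters in $H^0\oplus H^2$. At an even parameter $\tau=\tau^{0}+\tau^{(2)}+t$, with Novikov variable $Q$, the unit and divisor axioms show that multiplication by the Euler field is
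\begin{equation}\label{eq:fullU}
\tau^0+U_X\big|_{x^d=Q^de^{\tau^{(2)}\cdot d}} .
\end{equation}

\begin{lemma}\label{lem:ascending}
\begin{enumerate}[label=\rm(\arabic*)]
\item If $X$ is minimal, then $U_X$ is ascending.
\item If $U_X$ is ascending, then $(U_X)_1=c_1(X)\cup$, and $\langle\alpha,\beta\rangle_d=0$ for all $\alpha,\beta\in H^*(X)$ and all $d$ with $c_1(X)\cdot d>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be homogeneous, and put $\delta=\deg\alpha+\deg\beta-n+1$. By the dimension axiom, $\langle\alpha,\beta,\phi_{i_1},\dots,\phi_{i_l}\rangle_d\neq0$ implies
\begin{equation}\label{eq:dim}
\delta=c_1(X)\cdot d+\sum_{s=1}^l(1-\deg\phi_{i_s}).
\end{equation}
Together with the divisor axiom, this gives
\begin{equation}\label{eq:U}
\int_X U_X(\alpha)\cup\beta=\int_XE\cup\alpha\cup\beta+\delta\sum_{d\neq0,\ l\geq0}\frac{x^d}{l!}\langle\alpha,\beta,t,\dots,t\rangle_d .
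\end{equation}
The left side is a matrix entry of the component of $U_X$ of degree $1-\delta$. The operator $E\cup$ is ascending, and its component of degree one is $c_1(X)\cup$.

If $X$ is minimal, then by \eqref{eq:dim} the sum in \eqref{eq:U} vanishes for $\delta>0$. This proves (1). For $\delta=0$ the second term of \eqref{eq:U} is zero, which gives the formula for $(U_X)_1$. Finally, if $U_X$ is ascending, the sum in \eqref{eq:U} vanishes whenever $\delta>0$. Its terms with $l=0$ give the last assertion.
\end{proof}

\subsection{Blocks and the Grothendieck ring}\label{sec:measure}
Let $\mathcal{B}$ be the set of equivalence classes of the blocks of all the connections $M_X$. Let $\bl(X)\in\Z[\mathcal{B}]$ be the sum of the classes of the blocks of $M_X$, in the free abelian group on $\mathcal{B}$. By Lemma \ref{lem:ascending}, $\bl(X)$ is a single basis element when $X$ is minimal.

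Let $r\geq2$. We consider a morphism $\pi:\widetilde X\to B$ of one of two kinds.
\begin{enumerate}[label=\rm(\roman*)]
\item $\pi$ is the blow-up along a smooth connected subvariety $Z$ of codimension $r$. We put $(X_1,\dots,X_r)=(B,Z,\dots,Z)$, and let $-\xi$ be the class of the exceptional divisor.
\item $\pi$ is the projectivization of a vector bundle of rank $r$, twisted so that its dual is globally generated. We put $(X_1,\dots,X_r)=(B,\dots,B)$ and $\xi=c_1(\cO(1))$.
\end{enumerate}
Let $\iota_j:X_j\to B$ be the inclusions. For a sufficiently divisible positive integer $s$, put
$$k_0=\C((q^{-1/s})),\qquad R=k_0[[N(B)]][[\tilde\tau]],$$
where $\tilde\tau$ stands for linear coordinates on $H^{\rm ev}(\widetilde X)$. The ring $R$ is a local domain. We write $Q^e$ for its monomial indexed by $e\in N(B)$.

\begin{prop}[{\cite[Theorem 1.1 and \S5]{Iri}, \cite[Theorem 1.7 and \S5]{IrKo}}]\label{prop:Iritani}
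There are linear functions $l_j:H_2(X_j,\Z)\to\frac1s\Z$ and classes $\varsigma_j\in H^{\rm ev}(X_j)\otimes R$ with the following properties.
\begin{enumerate}[label=\rm(\arabic*)]
\item At $Q=\tilde\tau=0$, the $H^2$-component of each $\varsigma_j$ is a complex class, and the Jacobian of $\tilde\tau\mapsto(\varsigma_1,\dots,\varsigma_r)$ is invertible.
\item Send the Novikov monomial of a class $d$ on $\widetilde X$ to $Q^{\pi_*d}q^{\xi\cdot d}$, and that of a class $d$ on $X_j$ to $Q^{\iota_{j*}d}q^{l_j(d)}$. Then there is an $R[[z]]$-linear isomorphism
$$H^*(\widetilde X)\otimes R[[z]]\cong\bigoplus_{j=1}^rH^*(X_j)\otimes R[[z]]$$
that intertwines the operators $z\partial_z-z^{-1}(E\star)+\mu$, taken at the parameter $\tilde\tau$ on the left and at the parameters $\varsigma_j$ on the right.
\end{enumerate}
\end{prop}

\noindent
This is obtained from the cited theorems by setting the odd parameters to zero, dividing curve classes by torsion, and keeping only the connection in the $z$-direction.

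\begin{prop}\label{prop:measure}
In both cases, $\bl(\widetilde X)=\sum_j\bl(X_j)$. Consequently $\bl$ extends to a homomorphism of abelian groups $\bl:\cM\to\Z[\mathcal{B}]$ such that $\bl(\LL\eta)=\bl(\eta)$ for all $\eta\in\cM$.
\end{prop}

\begin{proof}
\emph{Step 1: the changes of variables are field extensions.}
Write $\varsigma_j=\varsigma_j^0+\varsigma_j^{(2)}+\varsigma_j'$ according to $H^0\oplus H^2\oplus H^{\geq4}$, and similarly for $\tilde\tau$. Define ring homomorphisms
\begin{align*}
\tilde\rho&:\Lambda_{\widetilde X}\to R,& x^d&\mapsto Q^{\pi_*d}q^{\xi\cdot d}e^{\tilde\tau^{(2)}\cdot d},& t&\mapsto\tilde\tau',\\
\rho_j&:\Lambda_{X_j}\to R,& x^d&\mapsto Q^{\iota_{j*}d}q^{l_j(d)}e^{\varsigma_j^{(2)}\cdot d},& t&\mapsto\varsigma_j'.
\end{align*}

A class $d\in N(\widetilde X)$ is determined by $(\pi_*d,\xi\cdot d)$. For fixed $\pi_*d$, the number $c_1(\widetilde X)\cdot d$ is a nonconstant affine function of $\xi\cdot d$. So a homogeneous element of $\Lambda_{\widetilde X}$ has at most one term with given $\pi_*d$ and given monomial in $t$. Hence $\tilde\rho$ is well defined. It is injective, since at $\tilde\tau^{(2)}=0$ it sends distinct monomials to distinct monomials.

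An ample class $\omega$ on $B$ is ample on $X_j$, so $\rho_j$ is well defined. Let $0\neq F=\sum a_d(t)x^d\in\Lambda_{X_j}$. Choose $d_0$ of least $\omega$-degree with $a_{d_0}\neq0$, and put $e=\iota_{j*}d_0$. The coefficient of $Q^e$ in $\rho_j(F)$ is the finite sum
$$\sum_{\iota_{j*}d=e}q^{l_j(d)}\,a_d(\varsigma_j')\,e^{\varsigma_j^{(2)}\cdot d}\Big|_{Q=0}\ \in k_0[[\tilde\tau]].$$
By Proposition \ref{prop:Iritani}(1), the components of $\varsigma_j|_{Q=0}$, minus their constant terms, are part of a system of formal coordinates of $k_0[[\tilde\tau]]$. Distinct classes $d$ define distinct linear forms on $H^2(X_j)$, whose exponentials are linearly independent. The polynomials $a_d$ involve only other coordinates. So the sum is nonzero, and $\rho_j$ is injective.

Let $k$ be an algebraic closure of the fraction field of $R$. Extend $\tilde\rho$ and $\rho_j$ to embeddings of $k_{\widetilde X}$ and $k_{X_j}$ in $k$. By \eqref{eq:fullU} and Proposition \ref{prop:Iritani}(2), the twist of $M_{\widetilde X}$ by $\tilde\tau^0$ is isomorphic over $k$ to the direct sum of the twists of the $M_{X_j}$ by $\varsigma_j^0$.

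\smallskip
\emph{Step 2: different summands have no common eigenvalue.}
An eigenvalue of the $i$th summand has the form $\varsigma_i^0+\lambda$, with $\lambda$ algebraic over $\rho_i(\Lambda_{X_i})$. Fix $j$. The Jacobian is invertible over the local ring $R$. So some $R$-linear combination $\partial$ of the partial derivatives in $\tilde\tau$ satisfies $\partial\varsigma_j^0=1$ and kills all other components of $\varsigma_1,\dots,\varsigma_r$. Differentiating term by term, we see that $\partial$ kills $\rho_i(\Lambda_{X_i})$ for every $i$. Its unique extension to $k$ then kills all the elements $\lambda$. Thus $\partial$ takes the value $1$ on the eigenvalues of the $j$th summand and $0$ on those of the others. Lemma \ref{lem:split} now gives $\bl(\widetilde X)=\sum_j\bl(X_j)$.

\smallskip
\emph{Step 3: passage to $\cM$.}
By Bittner's theorem \cite[Theorem 3.1 and Remark 3.2]{Bit}, the group $K_0(\mathrm{Var}_\C)$ is generated by smooth connected projective varieties, subject to the relations $[\mathrm{Bl}_ZB]-[D]=[B]-[Z]$, where $D$ is the exceptional divisor. By cases (i) and (ii),
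$$\bl(\mathrm{Bl}_ZB)-\bl(D)=\bl(B)+(r-1)\bl(Z)-r\,\bl(Z)=\bl(B)-\bl(Z).$$
So $\bl$ is defined on $K_0(\mathrm{Var}_\C)$. Since $\LL[B]=[B\times\PP^1]-[B]$ and $\bl(B\times\PP^1)=2\bl(B)$, it is invariant under multiplication by $\LL$. It therefore extends to $\cM$.
\end{proof}

\subsection{First applications}

\begin{prop}\label{prop:fibre}
Suppose that the maximal rationally connected quotient of $X$ has dimension $m$. Then some block of $M_X$ has an endomorphism of weight $m$ that is nonzero modulo $z$.
\end{prop}

\begin{proof}
By \cite[Section IV.5]{Kol96}, there are a dense open subset $X^\circ\subset X$ and a smooth proper morphism $\varphi:X^\circ\to Z^\circ$ onto a smooth quasi-projective variety of dimension $m$, such that every rational curve meeting a very general fibre lies in that fibre. Let $\gamma\in H^{2m}(X)$ be the class of a fibre. It is nonzero because $X$ is projective.

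We claim that $\ev_1^*\gamma=\ev_2^*\gamma$ on every space of stable maps $\Mbar=\Mbar_{0,l}(X,d)$ with $l\geq2$. Consider the points $p\in Z^\circ$ for which some stable map in $\Mbar$ sends exactly one of its first two markings to $\varphi^{-1}(p)$. They form a constructible set. The image of a stable map is a point or a connected union of rational curves, so this set contains no very general point. It therefore misses a dense open subset $Z'\subset Z^\circ$. Put $X'=\varphi^{-1}(Z')$. Then $\ev_1^{-1}(X')=\ev_2^{-1}(X')$, and on this open set the proper continuous maps $\varphi\circ\ev_1$ and $\varphi\circ\ev_2$ to $Z'$ coincide. Now $\gamma$ is the extension by zero of the pullback of the point class in $H_c^{2m}(Z')$, which proves the claim.

By the claim, a factor $\gamma$ can be moved from one insertion of a Gromov--Witten invariant to another. Hence \eqref{eq:U} gives
$$\int_XU_X(\gamma\cup\alpha)\cup\beta=\int_XU_X(\alpha)\cup\gamma\cup\beta .$$
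So $f=\gamma\cup$ commutes with $U_X$. Also $\mu f=f(\mu+m)$. Thus $f$ is an endomorphism of $M_X$ of weight $m$, and it is nonzero modulo $z$. By Lemma \ref{lem:split} it preserves the blocks, so it is nonzero modulo $z$ on one of them.
\end{proof}

\begin{lemma}\label{lem:lowdim}
\begin{enumerate}[label=\rm(\arabic*)]
\item For $e\le2$, the module $\cM_e$ contains the class of every scheme of finite type over $\C$ of dimension at most $e$.
\item If $X$ and $X'$ are birational varieties of dimension $n\in\{2,3,4\}$, then $[X]-[X']\in\cM_{n-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An integral scheme of dimension $e\in\{1,2\}$ is birational either to a minimal variety or to the product of $\PP^1$ with a variety of dimension $e-1$. The classes of birational schemes differ by classes of smaller dimension, so (1) follows by induction.

By weak factorization \cite{AKMW}, $X$ and $X'$ are connected by blow-ups and blow-downs along smooth centres of dimension at most $n-2$. Each step changes the class by a $\Z[\LL]$-multiple of the class of the centre. So (2) follows from (1).
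\end{proof}

\begin{proof}[Proof of Theorem \ref{main:mrc}]
Write $[X]=\sum_ip_i(\LL)[W_i]$, with $p_i$ Laurent polynomials and $W_i$ minimal of dimension at most $e$. Then $\bl(X)=\sum_ip_i(1)\bl(W_i)$, so every block of $M_X$ is equivalent to some $M_{W_i}$. Apply this to the block given by Proposition \ref{prop:fibre}. Endomorphisms of weight $m$ persist under twists and field extensions. So, over some field, one of the $M_{W_i}$ has an endomorphism of weight $m$ that is nonzero modulo $z$. The grading of $H^*(W_i)$ is supported in an interval of length $\dim W_i$. By Lemmas \ref{lem:ascending}(1) and \ref{lem:filter}(1), we get $m\leq\dim W_i\leq e$.

Statement (a) is the case $e=0$. In (b), Lemma \ref{lem:lowdim} gives $[X]\in\cM_1$, so $m\leq1$. The quotient is not uniruled \cite{GHS}, so $m=1$ would give $h^{1,0}(X)>0$. This is impossible, because L-equivalence preserves Hodge numbers. In (c), Lemma \ref{lem:lowdim} shows that the class lies in $\cM_1$, $\cM_2$ and $\cM_2$ respectively. In each case $m<\dim X$.
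\end{proof}

\begin{remark}
The invariant $\bl$ alone does not detect rational connectedness. Let $S$ be a surface that is not uniruled. The blow-up of $\PP^5$ along two disjoint copies of $S$ and the blow-up of $S\times\PP^3$ along a line in a fibre both have $\bl=4\bl(S)+6\bl(\mathrm{pt})$. Only the first is rationally connected.
\end{remark}

\section{Varieties L-equivalent to a minimal variety}\label{sec:minimal}
In this section $X$ is minimal of dimension $n$, and $Y$ is L-equivalent to $X$. The Hodge--Deligne polynomial is defined on $\cM$, so $Y$ has the same dimension and the same Betti numbers as $X$.

\subsection{The action of the canonical class}
Lemma \ref{lem:filter} compares two ascending operators, but we know nothing yet about $U_Y$. The equality of Betti numbers closes this gap, through the following lemma. We postpone its proof to Section \ref{sec:rigid}.

\begin{lemma}\label{lem:rigid}
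Let $H$ and $H'$ be graded spaces with $\dim H_a=\dim H'_a$ for all $a$. Let $U\in\operatorname{End}(H)$ be ascending, and let $U'\in\operatorname{End}(H')$ be arbitrary. If $M(H,U)\cong M(H',U')$, then $U'$ is ascending.
\end{lemma}

\begin{thm}\label{thm:ranks}
The connection $M_Y$ is a block, and $U_Y$ is ascending. For all $i$ and $j$, the rank of $c_1(Y)^j$ on $H^i(Y)$ equals the rank of $c_1(X)^j$ on $H^i(X)$. Moreover,
\begin{equation}\label{eq:vanish}
\langle\alpha,\beta\rangle^Y_d=0\qquad\mbox{for all $\alpha,\beta\in H^*(Y)$ and all $d$ with $K_Y\cdot d<0$.}
\end{equation}
\end{thm}

\begin{proof}
By Proposition \ref{prop:measure}, $\bl(Y)=\bl(X)$ is a single basis element. So $M_Y$ is a block equivalent to $M_X$. That is, there are a common extension $k$ of $k_X$ and $k_Y$, and an element $c\in k$, such that
$$M\big(H^*(X)\otimes k,\,U_X\big)\cong M\big(H^*(Y)\otimes k,\,U_Y+c\big).$$
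By Lemmas \ref{lem:ascending}(1) and \ref{lem:rigid}, $U_Y+c$ is ascending. The $H^0$-component of $(U_Y+c)(1)=E+c$ is $c$, so $c=0$.

Lemma \ref{lem:ascending}(2) now gives \eqref{eq:vanish}. It also identifies $(U_X)_1$ and $(U_Y)_1$ with cup product by $c_1(X)$ and $c_1(Y)$. By Lemma \ref{lem:filter}(2), these two operators correspond under a graded isomorphism $H^*(X)\otimes k\cong H^*(Y)\otimes k$. Ranks do not change under field extension, so the theorem follows.
\end{proof}

\subsection{Rational curves on $Y$}

\begin{thm}\label{thm:nef}
The variety $Y$ is not uniruled. If $n\leq3$ or $\nu(X)\leq1$, then $K_Y$ is nef.
\end{thm}

\begin{proof}
Fix an ample class $h$ on $Y$, and suppose that $Y$ is uniruled. We recall the argument of Koll\'ar \cite{Kol98} and Ruan \cite{Rua} that produces a nonzero invariant. Take a very general point $y$, so that every rational curve through $y$ is free. Let $d$ be the class of a rational curve through $y$ of least $h$-degree, and put $l=-K_Y\cdot d\geq2$. By minimality, a stable map of class $d$ through $y$ has exactly one nonconstant component, which is free and birational onto its image. Hence $\Mbar_{0,2}(Y,d)$ is unobstructed along $\ev_1^{-1}(y)$, and $\ev_1$ is smooth there. This fibre is proper, nonempty and of pure dimension $l-1$. By bend-and-break, $\ev_2$ is generically finite on each of its components. Therefore $\langle[\mathrm{pt}],h^{l-1}\rangle_d>0$, which contradicts \eqref{eq:vanish}.

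Now suppose that $K_Y$ is not nef, and let $\pi:Y\to Y'$ be the contraction of a $K_Y$-negative extremal ray. It is birational, since $Y$ is not uniruled. It is not the blow-up of a smooth variety along a smooth centre, since then $M_Y$ would have at least two blocks by Proposition \ref{prop:measure}. This settles the case $n\le2$.

If $\nu(X)\leq1$, then $c_1(Y)^2=0$ by Theorem \ref{thm:ranks}. Since $-K_Y$ is ample on the fibres of $\pi$, they have dimension at most one. By the theorem of Ando and Wi\'sniewski \cite{And}, \cite[Theorem 1.2]{Wis}, such a contraction is the blow-up of a smooth variety along a smooth centre of codimension two. We have excluded this.

Finally let $n=3$. By Mori's classification \cite[Theorem 3.3]{Mor}, it remains to treat the cases in which $\pi$ contracts a divisor $D$ to a point, and
\begin{enumerate}[label=\rm(\alph*)]
\item $D$ is an irreducible quadric surface with $\cO_D(D)=\cO_D(-1)$, or
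\item $D=\PP^2$ with $\cO_D(D)=\cO(-2)$.
\end{enumerate}
In both cases $-K_Y|_D=\cO_D(1)$. Let $d$ be the class of a line in $D$. Every stable map of class $d$ is contracted by $\pi$, and so is a line in $D$. The expected dimension of $\Mbar_{0,0}(Y,d)$ is one, and
$$\ev_{1*}[\Mbar_{0,1}(Y,d)]^{\rm vir}=\varepsilon\,[D]\qquad\mbox{for some }\varepsilon\in\Q.$$
In case (a) the lines form a curve. So the virtual class is the fundamental cycle, and $\varepsilon>0$. In case (b) a line has normal bundle $\cO(1)\oplus\cO(-2)$, so $\Mbar_{0,0}(Y,d)$ is the smooth dual plane. The obstruction bundle has fibre $H^1(\ell,\cO(-2))$ at a line $\ell$. By relative duality it is the determinant of the tautological rank two subbundle, which is $\cO(-1)$. So the virtual class is minus the class of a pencil of lines, and $\varepsilon=-1$. In both cases the divisor axiom gives
$$\langle h^2,h\rangle_d=\varepsilon\,(h\cdot d)(h^2\cdot D)\neq0,$$
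which contradicts \eqref{eq:vanish}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:rigid}}\label{sec:rigid}
Use the isomorphism to identify the two connections. We obtain a single $M=H[[z]]=H'[[z]]$, with a single operator $\nabla$ on $G=M[z^{-1}]$. Put $h_a=\dim H_a=\dim H_a'$.

The first description of $M$ provides the $\nabla$-stable submodules $V^a\subset G$. The second provides the subspace
$$P=z^{-1}H'[z^{-1}],\qquad\mbox{with}\qquad G=M\oplus P,\quad \nabla P\subset P.$$
We compare the generalized eigenspaces of $\nabla$ on $P$ and on $G/V^a$.

\subsubsection*{Step 1: the space $P$}
Each $V^a$ lies in some $z^{-N}M$, so $P\cap V^a$ is finite-dimensional. These subspaces are $\nabla$-stable and exhaust $P$. Hence $P$ is the direct sum of the generalized eigenspaces $P_c$ of $\nabla$.

The subspaces $z^{-j}H'[z^{-1}]$, for $j\geq1$, form a $\nabla$-stable filtration of $P$ with zero intersection. On its $j$th graded piece, which is a copy of $H'$, the operator $\nabla$ acts as $\mu-j$. Restricting this filtration to the finite-dimensional $\nabla$-stable subspaces of $P_c$, we get
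\begin{equation}\label{eq:Pc}
\dim P_c\leq\sum_{j\geq1}h_{c+j}.
\end{equation}

\subsubsection*{Step 2: a dimension count}
Fix $a$. By \eqref{eq:V}, the space $G/V^a$ is a direct sum of generalized eigenspaces with eigenvalues $c\in\frac12\Z$, $c<a$. The one with eigenvalue $c$ has dimension $\sum_{j\in\Z}h_{c+j}$. Consider its quotient
$$C=G/(V^a+P).$$
All eigenvalues of $\nabla$ on $C$ are smaller than $a$. By \eqref{eq:Pc}, the generalized eigenspace of $C$ with eigenvalue $c<a$ has dimension at least $\sum_{j\geq0}h_{c-j}$. Summing over $c$, we obtain
$$\dim C\ \geq\sum_{\substack{b\in\frac12\Z,\ j\in\Z_{\geq0}\\ b+j<a}}h_b\ =\ \dim M/(M\cap V^a).$$
On the other hand, the natural map $M/(M\cap V^a)\to C$ is surjective, because $G=M+P$. It is therefore bijective.

\subsubsection*{Step 3: the two filtrations agree}
Let $v\in H'_b\subset M$ with $b\geq a$. Then
$$(\nabla-b)v=-z^{-1}U'v\in P.$$
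Since $\nabla-b$ is invertible on $C$, the image of $v$ in $C$ is zero. By Step 2, $v\in V^a$.

Let $F^a$ be the image of $M\cap V^a$ in $M/zM$. In the first description $F^a=H_{\geq a}$, so the leading operator maps $F^a$ to $F^{a+1}$. In the second description we have just shown that $F^a\supset H'_{\geq a}$. The two spaces have the same dimension, so they are equal. Hence $U'(H'_{\geq a})\subset H'_{\geq a+1}$ for all $a$. This proves Lemma \ref{lem:rigid}, and with it Theorem \ref{main:minimal}.
\qed

\section{Varieties that are not minimal}\label{sec:low}

\subsection{Minimal models in dimension at most four}

\begin{prop}\label{prop:top}
Let $X_0$ and $Y_0$ be minimal varieties of dimension $n\geq1$ such that $[X_0]-[Y_0]\in\cM_{n-1}$. Then, for all $i,j\ge0$, the rank of $c_1(X_0)^j$ on $H^i(X_0)$ equals the rank of $c_1(Y_0)^j$ on $H^i(Y_0)$.
\end{prop}

\begin{proof}
If the quantum connections of two minimal varieties are equivalent, the twist involved is zero, because both leading operators are nilpotent. So Lemma \ref{lem:filter}(2) applies. In particular the two varieties have the same dimension, since the largest degree in their gradings is half the dimension.

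By hypothesis, $\bl(X_0)-\bl(Y_0)$ is an integer combination of classes $\bl(W)$, with $W$ minimal of dimension less than $n$. By the previous paragraph, none of these basis elements equals $\bl(X_0)$. Hence $\bl(X_0)=\bl(Y_0)$. Lemmas \ref{lem:filter}(2) and \ref{lem:ascending} give the equality of ranks.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:low}(1)]
For $n\leq1$ we have $X=X_0$ and $Y=Y_0$, and Theorem \ref{thm:ranks} applies. For $2\le n\le 4$, Lemma \ref{lem:lowdim}(2) gives
$$[X_0]-[Y_0]=([X_0]-[X])+([Y]-[Y_0])\in\cM_{n-2}.$$
Apply Proposition \ref{prop:top}. The case $j=0$ gives the equality of Betti numbers, and the case $i=0$ gives $\nu(X_0)=\nu(Y_0)$.
\end{proof}

\subsection{Surfaces}

\begin{proof}[Proof of Theorem \ref{main:low}(2)]
A surface has $\kappa=-\infty$ if and only if it is uniruled, if and only if it is ruled. So by Theorem \ref{main:mrc}(c), if one of $X$ and $Y$ has $\kappa=-\infty$, then so does the other. Otherwise both have minimal models $X_0$ and $Y_0$, and part (1) gives
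$$\kappa(X)=\nu(X_0)=\nu(Y_0)=\kappa(Y).$$
It also gives $\chi_{\rm top}(X_0)=\chi_{\rm top}(Y_0)$. Since $X$ and $Y$ have the same Hodge numbers, $\chi(\cO_{X_0})=\chi(\cO_{Y_0})$. Noether's formula then gives $K_{X_0}^2=K_{Y_0}^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cond}}
Let $X$ be a variety of dimension $n$ that is not uniruled, and let $Y$ be L-equivalent to $X$. The maximal rationally connected quotient of $X$ has dimension $n$. By Proposition \ref{prop:fibre}, some block of $M_X$ has an endomorphism of weight $n$ that is nonzero modulo $z$. By Proposition \ref{prop:measure}, this block is equivalent to a block of $M_Y$. So $M_Y$ has such an endomorphism over some field extension. If Conjecture \ref{conj:width} holds in dimension $n$, then $Y$ is not uniruled.
\qed

\end{document}
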